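\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb,amsmath}
\allowdisplaybreaks[1]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\Gdual}{\widehat{\mathbb{G}}}
\newcommand{\Bragg}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Mixed diffraction]{Stationary processes with mixed diffraction}
\author{Claude}
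\date{Autonomous unpublished manuscript}

\begin{abstract}
Lenz and Moody classified the ergodic stationary processes with a given pure point diffraction by their phase forms. We extend this classification to diffraction with a continuous component. It holds exactly when that component is a Foia\c{s}--Str\u{a}til\u{a} measure, and on $\RR^d$ we give a necessary and sufficient condition for this among measures carried by pseudorandom sets. For every $\beta<d/2$ we obtain nonzero continuous components with autocorrelation $O(|t|^{-\beta})$ for which the classification holds. No exponent above $d/2$ is possible. These appear to be the first mixing examples of the Foia\c{s}--Str\u{a}til\u{a} phenomenon.

We also construct a non-Gaussian ergodic process whose spectral measure is continuous and lives on an independent compact set. This answers a question left open by Parreau.
\end{abstract}

\maketitle

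\section*{Outline}

The homometry problem asks for all structures that have a given diffraction. Lenz and Moody \cite{LM} solved it for pure point diffraction, taking the structures to be ergodic spatial stationary processes. The additive relations among the Bragg peaks form a group $\cZ$. Every process determines a character of $\cZ$, its \emph{phase form}, and each character comes from exactly one process. Examples are discussed in \cite{Ter}.

A diffraction measure $\omega$ generally has a continuous part $\omega_c$ besides its pure point part $\omega_p$. Phase forms still make sense, and each of them is realized by adding independent Gaussian noise to the pure point solution. Our question is whether there are any other solutions. For absolutely continuous $\omega_c\neq0$ there always are. In general there are none precisely when $\omega_c$ is an \emph{FS measure}, that is, a spectral measure which forces an ergodic process to be Gaussian. This reduction is not difficult (\S\ref{phase}). The substance of the problem is to decide which measures are FS.

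Few such measures are known. Foia\c{s} and Str\u{a}til\u{a} \cite{FS} showed that continuous measures on Kronecker sets are FS. Certain sums of FS measures are again FS \cite{LP,LPT}. The strongest result that we know of is due to Parreau \cite{Par}, who replaced Kronecker sets by independent Helson sets. In none of these examples does the autocorrelation tend to $0$ at infinity, so none is mixing. Parreau points this out. He also records as open the question whether it suffices that the measure live on an independent compact set, and expects a negative answer. That question is natural from the standpoint of \cite{LM}, where absence of relations is exactly what makes the solution unique.

We show that for continuous diffraction the absence of relations is not sufficient, and is very far from necessary. Our positive results rest on a central limit theorem that holds for \emph{all} trigonometric polynomials with small coefficients and frequencies in a random set, even when the set has density $L^{-\eps}$ in a cube of side $L$ (\S\ref{pseudo} and \S\ref{clt}). It is carried over to ergodic systems in \S\ref{transfer}, and measures to which it applies are built in \S\ref{construction}. The counterexample is in \S\ref{independent}. The main theorems are assembled in \S\ref{homometry}.

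In brief:
\begin{itemize}
\item For every $\omega$, each phase form occurs. It occurs once if $\omega_c$ is FS, and uncountably often otherwise.
\item On $\RR^d$, if $\omega_c$ lives on a pseudorandom set, then phase forms classify the solutions if and only if $\omega_c$ is singular to its nontrivial translates.
\item There is a finite $\omega_c\ne0$ with autocorrelation in $L^p(\RR^d)$ for which phase forms classify the solutions if and only if $p>2$.
\item There is a finite $\omega_c$ on $E\cup-E$, with $E$ compact and independent, for which they do not.
\end{itemize}
We do not obtain an intrinsic description of all FS measures. Section \ref{independent} can be read directly after \S\ref{phase}.

\section{Notation}\label{notation}
This section fixes our conventions and recalls some standard facts.

\bigskip

Let $\GG$ be a second countable locally compact Abelian group. From \S\ref{pseudo} on, $\GG=\RR^d$ with the pairing $(k,t)=e^{2\pi ik\cdot t}$, and $|\cdot|$ is the maximum norm. A \emph{system} is a measurable, measure preserving action $(t,x)\mapsto tx$ of $\GG$ on a standard probability space $(X,\mu)$. We put $T_tf(x)=f((-t)x)$. The spectral measure $\rho_f$ of $f\in L^2(X,\mu)$ is defined by $\langle f\mid T_tf\rangle=\int(k,t)\dd\rho_f(k)$.

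In an ergodic system, $\cK$ denotes the $\sigma$-algebra generated by the eigenfunctions. These span $L^2(\cK)$, and $\rho_f$ is continuous if and only if $f\perp L^2(\cK)$. A centred stationary Gaussian process with continuous spectral measure generates a weakly mixing system, which is mixing if the covariance vanishes at infinity \cite[Ch.~14]{CFS}. Constants count as Gaussian.

A \emph{diffraction measure} is a positive symmetric measure $\omega$ on $\Gdual$ which is the Fourier transform of a measure on $\GG$, the autocorrelation. Its parts $\omega_p$ and $\omega_c$ are again diffraction measures \cite[Theorem 4.1]{LM}. A \emph{process with diffraction $\omega$} is an ergodic system together with a linear $\GG$-map $N:C_c(\GG)\to L^2(X,\mu)$ which takes real functions to real functions, whose range generates the $\sigma$-algebra, and which satisfies
\[ \|N(F)\|_2^2=\int|\widehat F|^2\dd\omega .\]
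These are the ergodic full spatial stationary processes of \cite{LM}. Two of them are isomorphic when the families $(N(F))_F$ have the same joint law. The assignment $\widehat F\mapsto N(F)$ extends to an isometric $\GG$-map $\theta:L^2(\Gdual,\omega)\to L^2(X,\mu)$, and $\rho_{\theta(H)}=|H|^2\omega$ \cite[\S3.2]{LM}.

On $\TT^d=\RR^d/\ZZ^d$ we write $e_\xi(y)=e^{2\pi i\xi\cdot y}$. \emph{Polynomial} means trigonometric polynomial, and \emph{within} refers to distance in $L^2$ unless stated otherwise. For $S\subset\ZZ^d$, $P_S$ is the orthogonal projection onto the functions with frequencies in $S$. We set
\[ \|g\|_A=\sum_\xi|\widehat g(\xi)|,\qquad \|g\|_{PM}=\sup_\xi|\widehat g(\xi)| .\]
The first norm is submultiplicative, and $\|gh\|_{PM}\le\|g\|_{PM}\|h\|_A$.

\section{Phase forms of processes with mixed diffraction}\label{phase}
In this section we attach a phase form to an arbitrary process, and reduce the question of whether it is a complete invariant to a question about $\omega_c$.

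\bigskip

Let $\Bragg$ be the set of atoms of $\omega$. Take the Abelian group with generators $[k]$, $k\in\Bragg$, and relations $[k][-k]=1$, together with $[0]=1$ if $0\in\Bragg$. The \emph{relator group} $\cZ$ is the kernel of the homomorphism $[k]\mapsto k$ from this group to $\Gdual$.

For a process $N$ with diffraction $\omega$ and $k\in\Bragg$, the function $f_k=\theta(1_{\{k\}})$ is an eigenfunction of constant modulus $\omega(k)^{1/2}$. As in \cite{LM} we fix the sign of $N$ by requiring $f_0>0$ if $0\in\Bragg$. Let $\cN(\GG,\omega)$ be the set of isomorphism classes of such processes. The formula
\[ f_{k_1}\cdots f_{k_m}=a^*([k_1]\cdots[k_m])\,\omega(k_1)^{1/2}\cdots\omega(k_m)^{1/2}\qquad(k_1+\dots+k_m=0)\]
defines a character $a^*$ of $\cZ$, the \emph{phase form} of $N$. So we have a map
\[ \Phi_\omega:\cN(\GG,\omega)\longrightarrow\widehat\cZ .\]

\begin{theorem}[Lenz, Moody {\cite[Theorem 11.2]{LM}}]\label{LMthm}
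If $\omega$ is pure point, then $\Phi_\omega$ is a bijection.
\end{theorem}

We write $N_{a^*}$ for the process with diffraction $\omega_p$ and phase form $a^*$, and $W$ for the centred Gaussian process with diffraction $\omega_c$.

Any process splits as $N=N_p+N_c$, where $N_p(F)=\theta(1_\Bragg\widehat F)$. On the factors that they generate, $N_p$ and $N_c$ are processes with diffraction $\omega_p$ and $\omega_c$, and $N_p$ has the same phase form as $N$. Conversely, let $N'$ and $N''$ be processes with diffraction $\omega_p$ and $\omega_c$. Place them on an ergodic joining, for instance a typical ergodic component of the product. Their ranges are orthogonal. Hence $N=N'+N''$ is a process with diffraction $\omega$, with $N_p=N'$ and $N_c=N''$.

\begin{definition}[compare \cite{LP,LPT}]
A continuous positive symmetric measure $\sigma$ on $\Gdual$ is an \emph{FS measure} if, in every ergodic system, every real $f\in L^2$ with $\rho_f\ll\sigma$ is Gaussian.
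\end{definition}

\begin{prop}\label{reduction}
The map $\Phi_\omega$ is onto for every diffraction measure $\omega$. If $\omega_c$ is FS, it is a bijection, and its inverse sends $a^*$ to the independent sum $N_{a^*}+W$. Otherwise every fibre of $\Phi_\omega$ is uncountable.
\end{prop}

\begin{proof}
The sums $N_{a^*}+W$ show surjectivity. Suppose that $\omega_c$ is FS and that $N$ has diffraction $\omega$. Then $N_c(F)$ is Gaussian for all real $F$, so $N_c$ has the law of $W$ and generates a weakly mixing factor. Conditional expectation onto this factor commutes with $T$, so it takes eigenfunctions to constants. Thus $N_c$ is independent of $\cK$, and in particular of $N_p$. By Theorem \ref{LMthm} the law of $N_p$ is determined by $a^*$.

Now suppose that some ergodic system contains a real non-Gaussian $f$ with $\rho_f=h\,\omega_c$. By the spectral theorem there is an isometric $\GG$-map from $L^2(\{h>0\},\omega_c)$ onto the cyclic space of $f$ with $h^{1/2}\mapsto f$. It takes $H\mapsto\overline{H(-\,\cdot)}$ to complex conjugation. Extend it to an isometry $\theta_1$ on $L^2(\omega_c)$ by using an independent Gaussian process on $\{h=0\}$. Let $\theta_0$ belong to a further independent copy of $W$. The product system is ergodic. For $0\le s\le1$ the isometry $\theta_s=s\theta_1+(1-s^2)^{1/2}\theta_0$ therefore defines a process with diffraction $\omega_c$.

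The characteristic function of $\theta_s(h^{1/2})$ is $\psi(s\lambda)e^{-\lambda^2\|f\|_2^2/2}$, where $\psi(\lambda)=e^{\lambda^2\|f\|_2^2/2}\int e^{i\lambda f}\dd\mu$. If $\psi(s\,\cdot)=\psi(s'\,\cdot)$ with $s<s'$, then iteration and continuity at $0$ give $\psi\equiv1$, which is false. So these processes are pairwise non-isomorphic. Joining them with $N_{a^*}$ gives uncountably many elements in the fibre over $a^*$.
\end{proof}

The following obstruction is known (see \cite{LPT} and \cite[\S5.1]{Par}). We include the short proof.

\begin{lemma}\label{translate}
An FS measure $\sigma$ on $\RR^d$ is singular to $\sigma*\delta_l$ for every $l\neq0$. In particular it has no absolutely continuous part.
\end{lemma}

\begin{proof}
Otherwise there is a finite $\nu\ne0$ with $\nu\ll\sigma$ and $\nu*\delta_l\ll\sigma$. Let $Z$ be the value at $0$ of a circularly symmetric complex Gaussian process with spectral measure $\nu$. Let $\chi$ be an independent eigenfunction with eigenvalue $l$, uniformly distributed on the unit circle. The product system is ergodic, and $f=\re(Z(1+\chi))$ has $\rho_f\ll\sigma$. Given $\chi$, it is centred Gaussian with a nonconstant variance. Hence $\int f^4>3(\int f^2)^2$ and $f$ is not Gaussian.
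\end{proof}

\section{Pseudorandom sets of frequencies}\label{pseudo}
In this section we isolate the two properties of random sets that we need. The first excludes large sumsets. The second says that the exponential of a polynomial with $m$ terms meets only about $m$ frequencies of the set.

\bigskip

For $L\ge2$ let $\Lambda_L=\{\xi\in\ZZ^d:|\xi|\le L^2\}$.

\begin{definition}
Let $D\in\NN$. A set $S\subset\ZZ^d$ is \emph{$(D,L)$-pseudorandom} if the following hold.
\begin{itemize}
\item[(P1)] $S$ contains no sumset $A+A'$ with $|A|=|A'|=D$.
\item[(P2)] Let $m\in\NN$ and $\zeta\in\ZZ^d$. Let $h$ be a real polynomial with at most $m$ terms, frequencies in $\Lambda_L$, and $\|h\|_2\le L$. Then $P_S(e_\zeta e^{ih})$ is within $DL^{-1/D}$ of a polynomial with at most $Dm$ terms.
\end{itemize}
\end{definition}

Both conditions become weaker as $D$ increases. The next lemma is a form of the argument of K\H{o}v\'ari, S\'os and Tur\'an \cite{KST}.

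\begin{lemma}\label{KSTlemma}
Let $S$ satisfy {\rm(P1)}.

{\rm(a)} If $\nu,\nu'$ are positive measures on $\ZZ^d$ of mass at most $1$ with all atoms at most $\eta$, then $\nu*\nu'(S)\le(D^2\eta)^{1/D^2}$.

{\rm(b)} Let $\Delta\subset\ZZ^d$ have at most $r$ elements. Then $|(J+\Delta)\cap S|\le D|J|+Dr^{D+1}$ for all finite $J\subset\ZZ^d$. For $u,v$ with frequencies in $S$,
\[ \sum_{\xi'-\xi\in\Delta}|\widehat u(\xi)|\,|\widehat v(\xi')|\le\big(D\|u\|_2+2Dr^{D+1}\|u\|_{PM}\big)\|v\|_2 .\]
\end{lemma}

\begin{proof}
(a) After adding small atoms we may assume that both masses are $1$. Sample $\xi_1,\dots,\xi_D$ from $\nu$ and $\xi'_1,\dots,\xi'_D$ from $\nu'$ independently. By Jensen's inequality, used twice, all sums $\xi_i+\xi'_j$ lie in $S$ with probability at least $(\nu*\nu'(S))^{D^2}$. By (P1) this event forces a repetition among the $\xi_i$ or among the $\xi'_j$. That has probability at most $D^2\eta$.

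(b) Let $X_\Delta$ be the set of $\xi\in\ZZ^d$ with $|(\xi+\Delta)\cap S|\ge D$. For each $D$-element set $A'\subset\Delta$, fewer than $D$ points $\xi$ satisfy $\xi+A'\subset S$. So $|X_\Delta|\le Dr^D$, which gives the first claim. In the sum, at most $2Dr^{D+1}$ pairs have $\xi\in X_\Delta$ or $\xi'\in X_{-\Delta}$, and each contributes at most $\|u\|_{PM}\|v\|_2$. Among the other pairs in $S\times S$, each $\xi$ and each $\xi'$ occurs fewer than $D$ times. Apply the Cauchy--Schwarz inequality to these.
\end{proof}

\begin{lemma}\label{union}
If $S$ is $(D,L)$-pseudorandom, then any subset of a union of $q$ translates of $S$ or $-S$ is $(D',L)$-pseudorandom, with $D'$ depending only on $D$ and $q$.
\end{lemma}

\begin{proof}
Both properties pass to subsets, translates and reflections. For a disjoint union, the errors and the numbers of terms in (P2) add. If the union contains $A+A'$ with $|A|=|A'|=D'$, then Lemma \ref{KSTlemma}(a), applied to the uniform measures on $A$ and $A'$, gives $1\le q(D^2/D')^{1/D^2}$. This fails for large $D'$.
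\end{proof}

\begin{prop}\label{random}
For $\eps>0$ there is $D=D(d,\eps)$ with the following property. If the points of $\Lambda_L$ are put into $S$ independently, each with probability at most $p=L^{-\eps}$, then $S$ is $(D,L)$-pseudorandom with probability tending to $1$ as $L\to\infty$.
\end{prop}

\begin{proof}
Fix an integer $q>4d/\eps$ and suppose $A+A'\subset S$ with $|A|=|A'|=q^3$. Take any $q$-element set $A_0\subset A$. Then choose a $q$-element set $A'_0\subset A'$ greedily so that the $q^2$ sums are distinct. This is possible because each choice excludes at most $q^2$ elements. After translating the two sets in opposite directions we have $0\in A_0$, and both lie in $\Lambda_L-\Lambda_L$. There are $O(L^{4dq})$ such pairs, and for each the probability of $A_0+A_0'\subset S$ is at most $L^{-\eps q^2}$. This proves (P1).

We turn to (P2). Since $\|\nabla e^{ih}\|_2=\|\nabla h\|_2=O(L^3)$, we have $\|P_S(e_\zeta e^{ih})\|_2=O(L^{-2})$ whenever $|\zeta|>L^5$. For given $m$, the remaining functions $e_\zeta e^{ih}$ have a $1/L$-net consisting of at most $L^{Cm}$ such functions, with $C=C(d)$. This follows from $\|e^{ih}-e^{ih'}\|_2\le\|h-h'\|_2$. The net does not depend on $S$. For $Q$ in the net put
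\[ Y=\sum_{\xi\in S}\min\big(1,\,mp^{-1/2}|\widehat Q(\xi)|^2\big).\]
This is a sum of independent variables with values in $[0,1]$, and $\EE Y\le mp^{1/2}$ by Parseval's identity. For $C'\ge3$, Chernoff's inequality bounds the probability of $Y\ge C'm$ by
\[ (ep^{1/2}/C')^{C'm}\le L^{-\eps C'm/2}.\]
Take $\eps C'/2\ge C+1$. With probability at least $1-\sum_{m\ge1}L^{-m}$ we then have $Y<C'm$ for all $m$ and $Q$. In that case the minimum equals $1$ for fewer than $C'm$ points of $S$, and the other points carry $\sum|\widehat Q(\xi)|^2\le C'p^{1/2}$. This gives (P2) for large $D$.
\end{proof}

\begin{definition}
A compact set $K\subset\RR^d$ is \emph{pseudorandom} if there are $D\in\NN$, a sequence $L_n\to\infty$ and $(D,L_n)$-pseudorandom sets $S_n$ with
\[ L_nK\subset S_n+[-1,1]^d .\]
A measure is \emph{pseudorandom} if it is concentrated on the union of an increasing sequence of such sets.
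\end{definition}

By Lemma \ref{union}, this includes all measures on countably many translates of one pseudorandom set.

\section{A central limit theorem}\label{clt}
In this section we determine the value distribution of polynomials with small coefficients and pseudorandom frequencies. It need not be Gaussian. A random set can contain many pairs $\xi\pm\zeta$ with the same $\zeta$, and so carry the product of a nearly Gaussian polynomial with $\cos2\pi\zeta\cdot y$. We show that an almost periodic variance of this kind is the only possible deviation.

\bigskip

\begin{theorem}\label{CLT}
Let $L_n\to\infty$ and let $S_n=-S_n\subset\Lambda_{L_n}$ be $(D,L_n)$-pseudorandom. Let $f_n$ be real polynomials with frequencies in $S_n$ such that $\|f_n\|_2\le B$ and $\|f_n\|_{PM}\to0$. Then there are polynomials $V_n$ with $\sup_n\|V_n\|_A<\infty$ and
\[ \sup_{0\le\lambda\le1}\big\|e^{i\lambda f_n}-e^{-\lambda^2V_n/2}\big\|_{PM}\longrightarrow0 .\]
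\end{theorem}

\subsection{Cutting into blocks}
Fix $M\in\NN$, put $\kappa=2^{-M}$, and drop the index $n$. Constants $C$ depend only on $B$, $D$ and $d$. Constants in $O(\cdot)$ may also depend on $M$. The symbol $o(\cdot)$ refers to $n\to\infty$ with $M$ fixed, and is uniform in all other variables. We write $\eps=DL^{-1/D}$.

Arrange the terms of $f$ by size:
\[ f=\widehat f(0)+\sum_{j\ge1}w_j,\qquad w_j=a_je_{\xi_j}+\overline{a_j}\,e_{-\xi_j},\qquad|a_1|\ge|a_2|\ge\cdots,\]
with $a_j=0$ for large $j$. Then $\sum_{i\ge1}2^i|a_{2^i}|^2\le2\sum_j|a_j|^2\le B^2$. Choose $i_0=i_0(n)\to\infty$ so slowly that $2^{i_0}\|f\|_{PM}^2\to0$. For some $i$ with $i_0\le i<i_0+M$, the numbers
\[ m_k=2^{i+kM},\qquad\alpha_k=|a_{m_k}|,\qquad s_k=\alpha_km_k^{1/2}\qquad(k\ge0)\]
satisfy
\begin{equation}\label{ssum}
\sum_ks_k^2\le B^2/M .
\end{equation}
Define the blocks $u_k=\sum_{m_k<j\le m_{k+1}}w_j$. We have
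\[ \Big\|f-\sum_ku_k\Big\|_2=o(1),\qquad\|u_k\|_{PM}\le\alpha_k=o(1),\qquad\|u_k\|_2=O(s_k).\]
Only the $O(\log L)$ nonzero blocks are considered below. Errors $O(\eps)$, summed over all blocks or pairs of blocks, therefore total $o(1)$.

Choose $r=r(n)\to\infty$ so slowly that $r^{D+1}=o(m_0^{1/2})$. Then $r^{D+1}\alpha_k=o(s_k)$. For $g\in L^2(\TT^d)$ let $g^\sharp$ be the sum of the $r$ largest terms of its Fourier series, with ties broken arbitrarily. Thus
\begin{equation}\label{sharp}
\|g-g^\sharp\|_{PM}\le r^{-1}\|g^\sharp\|_A,\qquad\|g^\sharp\|_A\le r^{1/2}\|g\|_2 .
\end{equation}
Put $U_k=(u_k^2)^\sharp$ and $V=\sum_kU_k$. Lemma \ref{KSTlemma}(b) gives $\|U_k\|_A\le D\|u_k\|_2^2+o(s_k^2)$, so
\begin{equation}\label{Vbound}
\sum_k\|U_k\|_A\le DB^2+o(1).
\end{equation}
Finally, for $0\le\lambda\le1$ set $g_k=\exp(i\lambda\sum_{l<k}u_l)$.

\subsection{Thinning one block}
Applied directly to $e^{iu_k}$, property (P2) yields a polynomial with about $m_{k+1}$ terms. This is useless, since $u_k$ itself may have that many. Random thinning reduces the number to about $m_k$, once a linear term has been removed.

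\begin{lemma}\label{thinning}
Let $0\le\tau\le\lambda\le1$ and $\zeta\in\ZZ^d$. Put
\[ g=e_\zeta g_k,\qquad G=ge^{i\tau u_k},\qquad H=G-g-i\tau u_kG^\sharp .\]
Then $P_SH$ is within $o(s_k)+O(\eps)$ of a polynomial with at most $Cm_k$ terms.
\end{lemma}

\begin{proof}
We drop the index $k$. Let $j$ run through $m<j\le m/\kappa$ and put $v_j=\tau w_j$, so that $|v_j|\le2\alpha$. Let $\delta_j\in\{0,1\}$ be independent with mean $\kappa$, and define
\[ h=\kappa^{-1}\sum_j\delta_jv_j,\qquad c=\exp\Big(\frac{1-\kappa}{2\kappa}\tau^2\|u\|_2^2\Big)=O(1),\qquad R=c\,g\,e^{ih}.\]
We claim that
\begin{equation}\label{claim}
\EE\,\big\|P_S\big(R-G-i(h-\tau u)G^\sharp\big)\big\|_2^2=o(s^2).
\end{equation}
Write $\partial_jR=R|_{\delta_j=1}-R|_{\delta_j=0}$. Expansion in the orthogonal products $\prod_{j\in I}(\delta_j-\kappa)$ gives
\begin{equation}\label{walsh}
R=\EE R+\sum_j(\delta_j-\kappa)\,\EE\partial_jR+R',\qquad\EE\|P_SR'\|_2^2\le\sum_{j<l}\EE\|P_S\partial_j\partial_lR\|_2^2 .
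\end{equation}
Uniformly on $\TT^d$ and in $(\delta_j)$ we have, for $j\neq l$,
\begin{equation}\label{derivs}
\partial_jR=i\kappa^{-1}v_jR+O(\alpha^2),\qquad\partial_j\partial_lR=-\kappa^{-2}v_jv_lR+O(\alpha^3).
\end{equation}
Let $\nu$ give mass $\kappa/(2m)$ to each frequency of $u$. Its mass is at most $1$ and its atoms are $o(1)$. For $Q\in L^2(\TT^d)$ let $\nu_Q$ be the measure on $\ZZ^d$ with weights $|\widehat Q(\xi)|^2$. We treat the three terms of \eqref{walsh} in turn.

\emph{The mean.} Since $\log(1+\kappa(e^{iv/\kappa}-1))=iv-\frac{1-\kappa}{2\kappa}v^2+O(|v|^3)$ for small real $v$,
\[ \EE R=G\exp\Big(-\frac{1-\kappa}{2\kappa}\Big(\sum_jv_j^2-\tau^2\|u\|_2^2\Big)+O(\alpha s^2)\Big).\]
The inner bracket has $O(m)$ coefficients, at the distinct frequencies $\pm2\xi_j$, each of modulus at most $\alpha^2$. So it is $O(1)$ pointwise and $O(\alpha s)$ in $L^2$. Hence $\|\EE R-G\|_2=o(s)$.

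\emph{The linear term.} Note that $i(h-\tau u)G^\sharp=\sum_j(\delta_j-\kappa)\,i\kappa^{-1}v_jG^\sharp$. Put $Q=\EE R-G^\sharp$. Then $\|Q\|_2=O(1)$, and $\|Q\|_{PM}=o(1)$ by \eqref{sharp} and the previous step. By independence, \eqref{derivs} and Lemma \ref{KSTlemma}(a),
\begin{align*}
\EE\Big\|P_S\Big(\sum_j(\delta_j-\kappa)\EE\partial_jR-i(h-\tau u)G^\sharp\Big)\Big\|_2^2
&\le O(1)\sum_j\|P_S(v_jQ)\|_2^2+O(m\alpha^4)\\
&\le O(s^2)\,\nu*\nu_Q(S)+O(\alpha^2s^2)=o(s^2).
\end{align*}

\emph{The remainder.} The measure $\nu*\nu_R$ has mass $O(1)$ and atoms $o(1)$, whatever the $\delta_j$ are. In the same way we get
\[ \EE\|P_SR'\|_2^2\le O(s^4)\,\EE\big[\nu*(\nu*\nu_R)(S)\big]+O(m^2\alpha^6)=o(s^2).\]
This proves \eqref{claim}.

As $\EE\sum_j\delta_j\le m$, Markov's inequality provides a choice of the $\delta_j$ with $\sum_j\delta_j\le3m$ for which $P_SH$ is within $o(s)$ of $P_S(R-g-ihG^\sharp)$. For this choice the real polynomial $\lambda\sum_{l<k}u_l+h$ has at most $8m$ terms and norm $O(1)$. So for large $n$, (P2) shows that $P_SR$ and $P_Sg$ are within $O(\eps)$ of polynomials with at most $8Dm$ terms. By Lemma \ref{KSTlemma}(b), $P_S(hG^\sharp)$ has at most $6Dm+Dr^{D+1}\le Cm$ terms.
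\end{proof}

\subsection{Adding the blocks}

\begin{lemma}\label{stein}
There are numbers $b_k$ with $\sum_kb_k\le CM^{-1/2}+o(1)$ such that
\[ \big\|(iu_k+\tau U_k)\,g_ke^{i\tau u_k}\big\|_{PM}\le b_k\qquad(0\le\tau\le\lambda\le1).\]
\end{lemma}

\begin{proof}
In the notation of Lemma \ref{thinning} we have to bound, uniformly in $\zeta$,
\begin{equation}\label{three}
\int u_kG-i\tau\int U_kG=\int u_kg+\int u_kH+i\tau\int\big(u_k^2G^\sharp-U_kG\big).
\end{equation}
Suppose that $P_SQ$ is within $\eta$ of a polynomial with $q$ terms. Splitting Parseval's sum at the frequencies of that polynomial, and using $S=-S$, we get
\begin{equation}\label{pairing}
\Big|\int u_kQ\Big|\le\alpha_kq^{1/2}\|P_SQ\|_2+\eta\|u_k\|_2 .
\end{equation}

For the first term of \eqref{three} write $g=e_\zeta+\sum_{l<k}e_\zeta(g_{l+1}-g_l)$. The $l$th summand has norm at most $\|u_l\|_2$. By (P2) its projection is within $2\eps$ of a polynomial with at most $4Dm_{l+1}$ terms. So \eqref{pairing} gives
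\[ \Big|\int u_kg\Big|\le\alpha_k+\sum_{l<k}\Big(Cs_k2^{-(k-l-1)/2}\|u_l\|_2+O(\eps)\Big).\]
We have $\sum_k\alpha_k\le Cm_0^{-1/2}=o(1)$. By \eqref{ssum} and Young's inequality, the sum of the right hand sides is at most $CM^{-1/2}+o(1)$.

For the second term, $\|G-g\|_2\le\|u_k\|_2$. Since $\|G\|_{PM}\le1$, Lemma \ref{KSTlemma}(b) gives $\|P_S(u_kG^\sharp)\|_2\le D\|u_k\|_2+o(s_k)$. Hence Lemma \ref{thinning} and \eqref{pairing} yield
\[ \Big|\int u_kH\Big|\le Cs_k\|u_k\|_2+o(s_k^2)+O(\eps).\]
These bounds also sum to at most $CM^{-1/2}+o(1)$.

The third integral equals $\int(u_k^2-U_k)G^\sharp-\int U_k(G-G^\sharp)$. By \eqref{sharp} its modulus is at most $2r^{-1/2}\|U_k\|_A$. By \eqref{Vbound} these bounds sum to $o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CLT}]
For $0\le\tau\le\lambda$ put
\[ \Psi_k(\tau)=g_ke^{i\tau u_k}\exp\Big(\frac{\tau^2}2U_k-\frac{\lambda^2}2\sum_{l\ge k}U_l\Big).\]
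Then $\Psi_k(\lambda)=\Psi_{k+1}(0)$, so these paths together lead from $e^{-\lambda^2V/2}$ to $\exp(i\lambda\sum_ku_k)$. We have $\Psi_k'(\tau)=(iu_k+\tau U_k)\Psi_k(\tau)$. By \eqref{Vbound} the last factor of $\Psi_k$ has $A$-norm at most $C$ for large $n$. Hence $\|\Psi_k'(\tau)\|_{PM}\le Cb_k$. Integrating and summing gives
\[ \big\|e^{i\lambda f}-e^{-\lambda^2V/2}\big\|_{PM}\le CM^{-1/2}+o(1),\qquad\|V\|_A\le DB^2+o(1).\]
Here $V$ does not depend on $\lambda$, and $C$ does not depend on $M$. It remains to let $M$ tend to infinity sufficiently slowly with $n$.
\end{proof}

\begin{remark}
The use of entropy bounds to control all polynomials on a random set at once goes back to Bourgain's work on $\Lambda(p)$ sets \cite{Bou1}. The thinning is Maurey's empirical method \cite{Pis}. The passage from Lemma \ref{stein} to the theorem follows the methods of Lindeberg and Stein.
\end{remark}

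\section{From pseudorandom spectrum to Gaussian processes}\label{transfer}
In this section we apply Theorem \ref{CLT} to long pieces of a typical orbit.

\bigskip

Fix an ergodic $\RR^d$-system and a sequence $L_n\to\infty$. For a function $g$ on $X$ and $x\in X$ put
\[ g_{n,x}(y)=g((L_ny)x),\qquad y\in[0,1)^d ,\]
and regard this as a function on $\TT^d$. By the mean ergodic theorem, $\int g_{n,x}\dd y\to\int g\dd\mu$ in $L^1(\mu)$ for $g\in L^1(\mu)$. We also need a weak form of the uniform Wiener--Wintner theorem of Bourgain \cite{Bou2}.

\begin{lemma}\label{WW}
If $g\in L^2(X,\mu)$ has continuous spectral measure, then $\int\|g_{n,x}\|_{PM}\dd\mu(x)\to0$.
\end{lemma}

\begin{proof}
Write $L=L_n$ and fix $\ell>0$. A Fourier coefficient of $g_{n,x}$ is the average over $[0,L]^d$ of a function $t\mapsto g(tx)e^{-2\pi ik\cdot t}$. Average this function first over its translates by $s\in[0,\ell]^d$. The resulting error is bounded, uniformly in $k$, by a function of $x$ with integral $O(\ell/L)$. By the Cauchy--Schwarz inequality, the squared modulus of the new average is at most
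\[ \ell^{-2d}\int_{[0,\ell]^d}\int_{[0,\ell]^d}\Big|L^{-d}\int_{[0,L]^d}g((t+s)x)\overline{g((t+s')x)}\dd t\Big|\dd s\dd s' ,\]
which does not involve $k$. As $n\to\infty$, its integral over $X$ tends to the average of $|\langle g\mid T_{s-s'}g\rangle|$ over $s,s'\in[0,\ell]^d$. By Wiener's lemma this tends to $0$ as $\ell\to\infty$.
\end{proof}

\begin{theorem}\label{gaussian}
Let $f\in L^2(X,\mu)$ be real, with $\rho_f$ continuous and pseudorandom. Then the conditional law of $f$ given $\cK$ is almost surely centred Gaussian. If moreover $\rho_f\perp\rho_f*\delta_l$ for all $l\ne0$, then $f$ is Gaussian and independent of $\cK$.
\end{theorem}

\begin{proof}
Put $Y_\lambda=\EE(e^{i\lambda f}\mid\cK)$. The main step is to show that
\begin{equation}\label{doubling}
Y_1=Y_{1/2}^4 .
\end{equation}
For $k\in\RR^d$ and $R\geq 1$, the Fourier coefficients $c_\xi(k)$ of $y\mapsto e^{2\pi ik\cdot y}$ on $[0,1)^d$ satisfy
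\begin{equation}\label{tail}
\sum_{|\xi-k|>R}|c_\xi(k)|^2\le C_d/R .
\end{equation}
Let $\delta>0$. Choose a pseudorandom compact set $K$ with $\rho_f(\RR^d\setminus K)\le\delta^2/2$, and use its scales $L_n$. Choose $R$ with $C_d\|f\|_2^2/R\le\delta^2/2$. Let $S_n$ be the set of lattice points at distance at most $R$ from $L_n(K\cup-K)$. For large $n$ it lies in $\Lambda_{L_n}$. By Lemma \ref{union} it is $(D,L_n)$-pseudorandom with $D$ independent of $n$. The spectral theorem gives
\[ \int|\widehat{f_{n,x}}(\xi)|^2\dd\mu(x)=\int|c_\xi(L_nk)|^2\dd\rho_f(k),\]
and therefore $\int\|f_{n,x}-P_{S_n}f_{n,x}\|_2^2\dd\mu(x)\le\delta^2$.

Let $\lambda\in\{1/2,1\}$, and let $Y_{\lambda,j}$ be finite sums of eigenfunctions converging to $Y_\lambda$ in $L^2$. By passing to almost everywhere convergent subsequences, and then using Fatou's lemma, we find a point $x$ and a subsequence along which
\begin{itemize}
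\item[(i)] $\int g_{n,x}\dd y\to\int g\dd\mu$ for $g=f^2$, $g=\min(1,|Y_1-Y_{1/2}^4|)$ and all $g=|Y_\lambda-Y_{\lambda,j}|^2$;
\item[(ii)] $\|g_{n,x}\|_{PM}\to0$ for $g=f$ and $g=e^{i\lambda f}-Y_\lambda$;
\item[(iii)] $f_n:=P_{S_n}f_{n,x}$ satisfies $\|f_{n,x}-f_n\|_2\le2\delta$.
\end{itemize}
We may also assume that the eigenfunction equations, and the bounds $|Y_\lambda|\le1$, hold almost everywhere along the orbit of $x$. Theorem \ref{CLT} applies to $(f_n)$ and provides $V_n$.

Consider $\Delta_n=(Y_\lambda)_{n,x}-e^{-\lambda^2V_n/2}$. By (i), \eqref{tail} and the bound on $\|V_n\|_A$, for each $\eta>0$ there are $\Delta_n'$ of bounded $A$-norm with $\limsup\|\Delta_n-\Delta_n'\|_2\le\eta$. Consequently $\langle\Delta_n\mid h_n\rangle\to0$ whenever $h_n$ is bounded in $L^2$ and $\|h_n\|_{PM}\to0$. By (ii) and Theorem \ref{CLT},
\[ \Delta_n=\big(e^{i\lambda f_{n,x}}-e^{i\lambda f_n}\big)+h_n\]
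with $h_n$ of this kind. So $\|\Delta_n\|_2^2\le2\delta\|\Delta_n\|_2+o(1)$ by (iii), and $\limsup\|\Delta_n\|_2\le2\delta$.

For complex numbers $a,b,z$ with $|b|\le1$ we have $\min(1,|a-b^4|)\le|a-z^4|+15|b-z|$. Take $z=e^{-V_n/8}$, $a=(Y_1)_{n,x}$ and $b=(Y_{1/2})_{n,x}$. With (i) this gives $\int\min(1,|Y_1-Y_{1/2}^4|)\dd\mu\le32\delta$. Since $\delta$ was arbitrary, \eqref{doubling} follows.

Apply \eqref{doubling} to all rational multiples of $f$. Almost surely, $Y_\lambda=(Y_{\lambda/2^j})^{4^j}$ for all $\lambda\in\QQ$ and $j\in\NN$. The conditional law of $f$ has mean $0$ and finite variance $v=\EE(f^2\mid\cK)$. Letting $j\to\infty$ gives $Y_\lambda=e^{-\lambda^2v/2}$, which is the first statement.

For the second, let $\chi$ be a unimodular eigenfunction with eigenvalue $l\ne0$. Then $\rho_{\chi f}=\rho_f*\delta_l$ is singular to $\rho_f$, so $\int v\chi\dd\mu=\langle\chi f\mid f\rangle=0$. The factor $\cK$ is a compact group whose characters are the eigenfunctions. So $v$ is constant, by the uniqueness of Fourier coefficients.
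\end{proof}

\section{FS measures with rapidly decaying autocorrelation}\label{construction}
In this section we thin a smooth density at random, on a rapidly increasing sequence of scales. Random constructions of measures with nearly optimal Fourier decay go back to Salem \cite{Sal}; see \cite{SS} for constructions by repeated thinning. Our task is to secure the hypotheses of Theorem \ref{gaussian} as well.

\bigskip

Fix $0<\beta<d/2$, and $\eps>0$ with $\beta+2\eps<d/2$.

\begin{lemma}\label{onestep}
There is $D=D(d,\eps)$ such that the following holds. Let $q\in C_c^\infty(\RR^d)$ be even and nonnegative, and let $\eta>0$. For all large $L$ there are a finite $(D,L)$-pseudorandom set $S$ and an even nonnegative $q'\in C_c^\infty(\RR^d)$ with
\begin{itemize}
\item[(i)] $\supp q'\subset\supp q\cap L^{-1}(S+[-1,1]^d)$;
\item[(ii)] $|\widehat{q'}(t)-\widehat q(t)|\le\eta(1+|t|)^{-\beta}$ for all $t$;
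\item[(iii)] $\int_{U+l}q'\le\eta$ whenever $|l|>3/L$, where $U=L^{-1}(S+[-2,2]^d)$.
\end{itemize}
\end{lemma}

\begin{proof}
Implied constants may depend on $q$. Take an even smooth $\varphi\ge0$, supported in $[-1,1]^d$, whose integer translates sum to $1$. Put $q_\xi(k)=q(k)\varphi(Lk-\xi)$. The set $I=\{\xi:q_\xi\ne0\}$ is symmetric, has $O(L^d)$ elements, and lies in $\Lambda_L$ for large $L$. Put each pair $\{\xi,-\xi\}\subset I$ into $S$ independently with probability $p=L^{-\eps}$, and let
\[ q'=p^{-1}\sum_{\xi\in S}q_\xi .\]
Then (i) holds. By Proposition \ref{random}, applied to one point from each pair, and Lemma \ref{union}, $S$ is $(D,L)$-pseudorandom with probability tending to $1$. We show that (ii) and (iii) also hold with probability tending to $1$.

Let $w(t)=(1+|t|/L)^{-2d}$. Integration by parts gives $\widehat{q_\xi}(t)=O(L^{-d}w(t))$, and
\[ \widehat{q'}(t)-\widehat q(t)=\sum_{\xi\in I}\big(p^{-1}1_S(\xi)-1\big)\widehat{q_\xi}(t).\]
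For $|t|\ge L^2$ this is $O(L^\eps|t|^{-d})$, which suffices. For fixed $t$, Hoeffding's inequality shows that its modulus exceeds $L^{2\eps-d/2}w(t)$ with probability at most $4\exp(-cL^{2\eps})$, where $c>0$. Apply this on a grid of mesh $L^{-4d}$ in $|t|\le L^2$. Since the gradient of the sum is $O(L^\eps)$, we obtain the bound $O(L^{2\eps-d/2}w(t))$ for all $|t|\le L^2$. As $w(t)\le L^\beta(1+|t|)^{-\beta}$, (ii) follows.

For $\zeta\ne0$, the variable $|S\cap(S+\zeta)|$ has mean at most $p^2|I|+1$. It changes by at most $4$ when one pair is added or removed. By the bounded differences inequality it is $O(p^2L^d)$, except with probability at most $\exp(-cL^{d-4\eps})$. Here $4\eps<d$, and only $O(L^d)$ values of $\zeta$ matter, so we may assume this bound for all $\zeta\neq0$. Now let $|l|>3/L$. If $\xi\in S$ and $\supp q_\xi$ meets $U+l$, then $\xi\in S+\zeta$ for a lattice point $\zeta$ with $|\zeta-Ll|\le3$. There are at most $7^d$ such $\zeta$ and none is $0$. Since $\int q_\xi=O(L^{-d})$, the integral in (iii) is $O(p)$.
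\end{proof}

\begin{prop}\label{existence}
Let $q_0\in C_c^\infty(\RR^d)$ be even and nonnegative, and let $\eta>0$. There is a finite pseudorandom FS measure $\sigma$, supported in $\supp q_0$, with
\[ |\widehat\sigma(t)-\widehat{q_0}(t)|\le\eta(1+|t|)^{-\beta}\qquad(t\in\RR^d).\]
\end{prop}

\begin{proof}
Obtain $q_n$ and $U_n$ from $q_{n-1}$ by Lemma \ref{onestep}, with parameters $\eta_n$ and $L_n\ge n$, starting from $\eta_1=\eta/2$. After step $n$, choose a smooth $\psi_n$ with $1_{\supp q_n}\le\psi_n\le1_{U_n}$. Then choose $\eta_{n+1}\le\eta_n/2$ with $\eta_{n+1}\|\widehat{\psi_n}\|_1\le\eta_n$.

By (ii) the measures $q_n\dd k$ converge weakly to a symmetric measure $\sigma$ satisfying the stated estimate. It is continuous, because $\widehat\sigma$ vanishes at infinity. It lives on $K=\bigcap_n\supp q_n$, which is pseudorandom by (i). For $l\ne0$ and large $n$, (iii) and $\|\widehat\sigma-\widehat{q_n}\|_\infty\le2\eta_{n+1}$ give
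\[ \sigma(K+l)\le\int\psi_n(k-l)\dd\sigma(k)\le\eta_n+2\eta_{n+1}\|\widehat{\psi_n}\|_1\le3\eta_n .\]
So $\sigma(K+l)=0$ and $\sigma\perp\sigma*\delta_l$. These properties pass to every $\rho_f\ll\sigma$. By Theorem \ref{gaussian}, $\sigma$ is FS.
\end{proof}

\section{A non-Gaussian process on an independent set}\label{independent}
In this section we start from a single wave and destroy the relations among its frequencies one at a time, at an arbitrarily small cost in $L^2$. The limiting procedure is in the spirit of Anosov and Katok \cite{AK}. \emph{Independent} means linearly independent over $\QQ$.

\bigskip

\subsection{Destroying one relation}
Let $F=\sum_{a\in A}c_ae_a$ be a polynomial on $\TT^r$, where every $a$ in the finite set $A$ has first coordinate $1$. Given $s\in\RR^r$ and $J\in\NN$, define a measure preserving map $\pi:\TT^r\times\TT^J\to\TT^r$ by
\[ \pi(y,z)=y+\Psi(z)s,\qquad\Psi(z)=\#\{j:z_j\in[0,1/2)\}.\]
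Then $F\circ\pi=\sum_ac_ae_a(y)\chi_a(z)$ with $\chi_a=e^{2\pi i(a\cdot s)\Psi}$. An \emph{extension} of $F$ is a finite partial sum
\[ F'=\sum_{a\in A}\sum_{b\in B_a}c_a\widehat{\chi_a}(b)\,e_{(a,b)}\]
of the Fourier series of $F\circ\pi$. Its \emph{error} is $\|F'-F\circ\pi\|_2$. We call $(a,b)$ a \emph{child} of $a$, and speak of descendants and ancestors when extensions are iterated. The squared moduli of the coefficients of the children of $a$ sum to at most $|c_a|^2$. Any linear relation among frequencies also holds among their ancestors. A \emph{circuit} is a minimal dependent set of frequencies.

\begin{lemma}\label{kill}
Let $\delta>0$.

{\rm(a)} There is an extension with error at most $\delta$ and $\|F'\|_{PM}\le\delta$.

{\rm(b)} Let $\{a_1,\dots,a_m\}$ be a circuit of $F$, or of a polynomial from which $F$ arose by extensions. There is an extension $F'$ of $F$, with error at most $\delta$, in which any descendants $a_1',\dots,a_m'$ of $a_1,\dots,a_m$ respectively are independent.
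\end{lemma}

\begin{proof}
Under the probability distribution $|\widehat{\chi_a}(b)|^2$ on $\ZZ^J$, the coordinates of $b$ are independent and identically distributed. Each is nonzero with probability
\[ p_a=1-\big|\tfrac12(1+e^{2\pi ia\cdot s})\big|^2=\sin^2(\pi a\cdot s).\]

(a) Take $s=(1/4,0,\dots,0)$. Then $p_a=1/2$, so $|\widehat{\chi_a}(b)|^2\le2^{-J}$. Choose $J$ large, and then the sets $B_a$ large.

(b) The circuit has a relation $\sum n_ia_i=0$, unique up to scaling, with all $n_i\ne0$. As the first coordinates are $1$, we have $m\ge3$. Number the $a_i$ so that $|n_1|$ is minimal, and put $\Sigma=\sum_{i\ge2}n_i^2\ge2n_1^2$. The vector $x=(-\Sigma/n_1,n_2,\dots,n_m)$ is orthogonal to $(n_i)$, so it lies in the range of $s\mapsto(a_i\cdot s)_i$. Also $x_1^2\ge2\Sigma>\sum_{i\ge2}x_i^2$. Taking a preimage of a small multiple of $x$, we find $s$ and $\eta>0$ with
\[ p_{a_1}>p_{a_2}+\dots+p_{a_m}+m\eta .\]
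If the circuit belongs to an earlier polynomial, pad $s$ with zeros. Then $p_a=p_{a_i}$ for each $a\in A$ that descends from $a_i$.

By the law of large numbers, for large $J$ we achieve error at most $\delta$ with sets $B_a$ all of whose members have between $(p_a-\eta)J$ and $(p_a+\eta)J$ nonzero coordinates. Let $b_i\in\ZZ^J$ be the new coordinates of $a_i'$. A nontrivial relation among the $a_i'$ must be a multiple of $(n_i)$, and so gives $\sum n_ib_i=0$. This is impossible, since $b_1$ has more nonzero coordinates than $b_2,\dots,b_m$ together.
\end{proof}

\subsection{The limit}

\begin{prop}\label{counter}
There are an independent compact set $E\subset\RR^d$, an ergodic $\RR^d$-system and $f\in L^2(X,\mu)$ such that $\rho_f$ is continuous and supported on $E$, but $\re f$ is not Gaussian.
\end{prop}

\begin{proof}
\emph{The function.} Let $F_1=e_1$ on $\TT$. Limits in law of Gaussian variables are Gaussian. So there is $\delta>0$ such that, on any probability space, no Gaussian variable is within $\delta$ of a variable with the law of $\re F_1$.

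Form successive extensions $F_n=\sum_{a\in A_n}c_ae_a$ on $X_n=\TT^{r_n}$, with maps $\pi_n:X_{n+1}\to X_n$ and errors at most $2^{-n}\delta$. Use Lemma \ref{kill}(a) infinitely often, so that $\|F_n\|_{PM}\to0$. Schedule the uses of Lemma \ref{kill}(b) so that every circuit of every $F_n$ is treated at some time. Let $(X,\mu)$ be the inverse limit of the $X_n$ with their Haar measures. Viewed on $X$, the $F_n$ converge in $L^2$ to a function $f$ with $\|f-F_1\|_2\le\delta$. So $\re f$ is not Gaussian.

For finitely many distinct infinite lines of descent, the members at stage $n$ are independent once $n$ is large. Indeed, they are eventually distinct, and their space of relations decreases with $n$ and so stabilizes. If the limit space were nonzero, the members at a late stage would contain a circuit. Treating that circuit would make the space smaller.

\emph{The action.} We choose independent vectors $\alpha_1,\alpha_2,\ldots\in\RR^d$ inductively. They define ergodic actions $R^n_ty=y+(\alpha_j\cdot t)_{j\le r_n}$ on $X_n$, for which $e_a$ has eigenvalue $k(a)=\sum_ja_j\alpha_j$. Fix a total sequence $(g_j)$ in $L^2(X,\mu)$ such that $|g_j|\le1$ and $g_j$ factors through $X_j$. Once $\alpha_1,\dots,\alpha_{r_n}$ are known, choose $\ell_n\ge\ell_{n-1}+1$ and $0<\eps_n\le\eps_{n-1}/2$, where $\ell_0=\eps_0=1$, such that
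\begin{itemize}
\item[(1)] the averages of $g_1,\dots,g_n$ under $R^n$ over $[0,\ell_n]^d$ differ from their means by at most $1/n$ in $L^1$;
\item[(2)] every nonzero vector $\sum_{a\in A_n}m_ak(a)$, with $m_a\in\ZZ$ and $\sum|m_a|\le n+1$, has norm greater than $(n+1)\eps_n$.
\end{itemize}
Then choose the $\alpha_j$ with $r_n<j\le r_{n+1}$ so small that
\begin{itemize}
\item[(3)] $|k(a')-k(a)|\le\eps_n/2$ whenever $a'$ is a child of $a\in A_n$;
\item[(4)] outside a subset of $X_{n+1}$ of measure at most $2^{-n}$, $\pi_nR^{n+1}_t=R^n_t\pi_n$ for all $|t|\le\ell_n$.
\end{itemize}
Condition (4) can be met because $\Psi$ is locally constant off a closed null set.

By the Borel--Cantelli lemma, almost every $x=(x_n)\in X$ has the following property: for each $\ell$ and all large $n$, $\pi_nR^{n+1}_tx_{n+1}=R^n_tx_n$ for all $|t|\le\ell$. For such $x$, let $tx$ be the point of $X$ whose $n$th coordinate is $R^n_tx_n$ for all large $n$. Then $tx$ has the same property, and we obtain a measurable action of $\RR^d$. Outside a set of measure at most $2^{1-n}$,
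\begin{equation}\label{shadow}
(tx)_n=R^n_tx_n\qquad\text{for all }|t|\le\ell_n .
\end{equation}
It follows that the action preserves $\mu$. By (1) and \eqref{shadow}, the averages of each $g_j$ over $[0,\ell_n]^d$ tend to its mean. So the action is ergodic.

\emph{The spectral measure.} By \eqref{shadow}, $F_n(R^n_tx_n)\to f(tx)$ in measure for each $t$. The norms converge as well, so the convergence holds in $L^2$. Hence $\rho_f$ is the weak limit of the measures $\sum_{a\in A_n}|c_a|^2\delta_{k(a)}$.

The closed balls of radius $\eps_n$ about the points $k(a)$, $a\in A_n$, are disjoint by (2). By (3) the ball of a child lies in the ball of its parent. Let $E$ be the set of points that lie in a ball of every stage. It is compact and supports $\rho_f$. The ball about $k(a)$ has measure at most $|c_a|^2$, so $\rho_f$ is continuous.

Finally let $k_1,\dots,k_q\in E$ be distinct, and let $m_1,\dots,m_q$ be integers, not all zero. The $k_i$ determine distinct lines of descent. For large $n$ their members $a_1,\dots,a_q\in A_n$ are independent, so $\sum m_ik(a_i)\ne0$. For $n\ge\sum|m_i|$, (2) gives
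\[ \Big|\sum m_ik_i\Big|\ge\Big|\sum m_ik(a_i)\Big|-n\eps_n>0 .\]
So $E$ is independent.
\end{proof}

\begin{remark}
Parreau \cite[Theorem 2]{Par} proved that a function with continuous spectral measure on an independent compact set is Gaussian if it satisfies Carleman's moment condition. Proposition \ref{counter} shows that this hypothesis cannot be dropped. Counterexamples under the weaker assumption that the Gaussian system has simple spectrum are already in \cite{Par}.
\end{remark}

\section{The homometry problem}\label{homometry}
We can now state the main results. The first extends Theorem \ref{LMthm} on $\RR^d$, which is the case $\omega_c=0$. The second shows how far the extension reaches.

\bigskip

\begin{theorem}\label{main1}
Let $\omega$ be a diffraction measure on $\RR^d$ whose continuous part is pseudorandom. For every process $N$ with diffraction $\omega$ and every real $F$, the conditional law of $N(F)$ given $\cK$ is Gaussian with mean $N_p(F)$. Moreover, the following assertions are equivalent:
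\begin{itemize}
\item[(i)] $\Phi_\omega:\cN(\RR^d,\omega)\to\widehat\cZ$ is a bijection.
\item[(ii)] $\omega_c\perp\omega_c*\delta_l$ for all $l\ne0$.
\end{itemize}
In this case the processes in $\cN(\RR^d,\omega)$ are exactly the independent sums $N_{a^*}+W$, $a^*\in\widehat\cZ$.
\end{theorem}

\begin{proof}
The function $N_p(F)$ is $\cK$-measurable, and Theorem \ref{gaussian} applies to $N_c(F)$. By Theorem \ref{gaussian} and Lemma \ref{translate}, (ii) holds if and only if $\omega_c$ is FS. Now use Proposition \ref{reduction}.
\end{proof}

\begin{theorem}\label{main2}
In the following, $\sigma$ denotes a nonzero finite continuous positive symmetric measure on $\RR^d$, and $\omega_p$ a pure point diffraction measure.

{\rm(a)} Let $0<\beta<d/2$ and $\eta>0$, and let $q\in C_c^\infty(\RR^d)$ be even, nonnegative and nonzero. There is $\sigma$ with
\[ |\widehat\sigma(t)-\widehat q(t)|\le\eta(1+|t|)^{-\beta}\qquad(t\in\RR^d)\]
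such that $\Phi_{\omega_p+\sigma}$ is a bijection for every $\omega_p$.

{\rm(b)} Let $1\le p<\infty$ and fix $\omega_p$. There is $\sigma$ with $\widehat\sigma\in L^p(\RR^d)$ for which $\Phi_{\omega_p+\sigma}$ is a bijection if and only if $p>2$.

{\rm(c)} There are an independent compact set $E$ and a measure $\sigma$ on $E\cup-E$ such that, for every $\omega_p$, all fibres of $\Phi_{\omega_p+\sigma}$ are uncountable.
\end{theorem}

\begin{proof}
We use Proposition \ref{reduction} throughout. Part (a) is Proposition \ref{existence}, where we may assume $\eta<\widehat q(0)$ so that $\sigma\ne0$. For $p>2$, part (b) follows from (a) with $d/p<\beta<d/2$. For $p\le2$ the bounded function $\widehat\sigma$ lies in $L^2$. Then $\sigma$ is absolutely continuous, and by Lemma \ref{translate} it is not FS. For (c), let $\sigma$ be the sum of the measure $\rho_f$ of Proposition \ref{counter} and its reflection. Since $\rho_{\re f}\ll\sigma$, it is not FS.
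\end{proof}

\begin{remark}
(a) For $\sigma$ as in Theorem \ref{main2}(a), the unique process with diffraction $\sigma$ is mixing. Some convolution power of $\sigma$ is absolutely continuous, so every Borel set carrying $\sigma$ generates $\RR^d$ as a group. Thus additive relations abound, and yet they give rise to no further solutions.

(b) If $\omega_c\ne0$ is FS, then for a suitable $F\ge0$ the variable $N(F)$ has a nondegenerate independent Gaussian summand. It is therefore unbounded in both directions. So $\omega$ is not the diffraction of any ergodic point process, nor of any ergodic process of uniformly translation bounded real measures.
\end{remark}

\section{Concluding remarks}
We end with the case of lattice actions and with two questions.

\subsection{Actions of $\ZZ^d$}
The FS property is usually studied for a single automorphism. Both of our examples carry over to $\ZZ^d$.

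Take $\sigma$ from Proposition \ref{existence} with support in $(-1/2,1/2)^d$, and view it on $\TT^d$. Let $f$ be a real function in an ergodic $\ZZ^d$-system with $\rho_f\ll\sigma$. For $s\in\RR^d$ let $f_s$ be its image under the spectral multiplier $k\mapsto e^{2\pi ik\cdot s}$, $k\in(-1/2,1/2)^d$. The function $(x,s)\mapsto f_s(x)$ on the suspension $X\times[0,1)^d$ is real and has spectral measure $\rho_f$ for the $\RR^d$-action. By Theorem \ref{gaussian} it is Gaussian and independent of the coordinate $s$, which is $\cK$-measurable. So $f_s$ is Gaussian for almost all $s$, and by continuity in $L^2$ so is $f=f_0$. Hence for every $\beta<d/2$ there is a nonzero FS measure on $\TT^d$ with Fourier coefficients $O(|n|^{-\beta})$.

In Proposition \ref{counter}, choose the $\alpha_j$ independent together with the standard basis of $\RR^d$. Take the averages in (1) over lattice points, and read (2) and the balls modulo $\ZZ^d$. The same proof then gives an ergodic $\ZZ^d$-system and a compact set $E\subset\TT^d$ without nontrivial integer relations.

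\subsection{Some open questions}
\begin{itemize}
\item Is there a nonzero FS measure with $\widehat\sigma(t)=O(|t|^{-d/2})$, or one with $\widehat\sigma\in L^p$ for all $p>2$ simultaneously? By Lemma \ref{KSTlemma}(a), a pseudorandom set has Hausdorff dimension less than $d$. So Theorem \ref{gaussian} cannot supply such a measure.
\item Is there an intrinsic description of all FS measures? By Proposition \ref{reduction} this is the same as describing all diffraction measures for which phase forms solve the homometry problem.
\end{itemize}

\end{document}
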